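\documentclass[10pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\1}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Viscous dispersive shocks for Benjamin--Ono]{Viscous dispersive shocks and the zero-dispersion limit for the Benjamin--Ono--Burgers equation on the circle}
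\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Benjamin--Ono equation on the circle with dispersion $\e$, viscosity $\nu$ and fixed smooth data, and let both parameters tend to zero. In the critical regime $\nu/\e^2\to\kappa\in(0,\infty)$, we prove that the dispersive shock created at a generic breaking point is governed by the damped Whitham equations, for as long as these have a regular one-phase solution. The description includes the breaking point and both edges of the shock, and we construct the required solution past the breaking time. The resulting limits depend on $\kappa$. For $\kappa=0$ the limit is, at all times, the alternating sum of Miller and Xu, and for $\kappa=\infty$ it is the entropy solution of Burgers' equation. The proof rests on a rotation of the unknown after which infinitely many conserved quantities of the Benjamin--Ono equation decrease along the viscous flow.
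\end{abstract}
\maketitle

\section{Introduction}
\noindent This paper concerns the Benjamin--Ono--Burgers equation
\begin{equation}\label{BOB}\tag{BOB}
\p_tu+\p_x(u^2-\e|D|u)=\nu\p_x^2u,\qquad u(0,x)=u_0(x),
\end{equation}
on $\T=\R/2\pi\Z$, where $\e>0$, $\nu\ge0$ and $D=-i\p_x$. It models long nonlinear waves that are both weakly dispersed and weakly damped \cite{ER}. We fix $u_0\in C^\infty(\T,\R)$, write $u^{\e,\nu}$ for the global smooth solution, and ask what happens as $\e,\nu\to0$.

Until the breaking time $T_+=-(\min 2u_0')^{-1}$ one expects the classical solution of Burgers' equation. After that, the two regularizations disagree. Viscosity alone produces shocks and selects the entropy solution $u_{\rm ent}$. Dispersion alone produces oscillations of wavelength $\e$, whose weak limit is
\begin{equation}\label{ZD}
ZD[u_0](t,x)=\int_\R\big(\1_{\la<u_0(x-2t\la)}-\1_{\la<0}\big)\,d\la .
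\end{equation}
This is the alternating sum of the branches of the multivalued Burgers solution. Viscosity damps a wave of length $\e$ at the rate $\nu/\e^2$, so the two mechanisms compete when this ratio has a finite positive limit. That is the case we are mainly interested in. The viscosity then changes the conserved quantities of the Benjamin--Ono equation by amounts of order one, and there is no solution formula to start from.

\subsection{Background and related works}
Zero-dispersion limits were first computed by Lax and Levermore \cite{LL}, for the KdV equation. For the Benjamin--Ono equation, the alternating sum was found by Miller and Xu \cite{MX} for a class of positive data on the line. It was extended to general data on the line by G\'erard \cite{Ge}, and to the circle by Gassot \cite{Ga} and M{\ae}hlen \cite{Ma}. The last paper treats all bounded data, writes the limit in the kinetic form \eqref{ZD}, and identifies it with Brenier's transport-collapse operator \cite{Br}, whose iterates converge to $u_{\rm ent}$. The oscillations themselves are described formally by the Whitham theory of Dobrokhotov and Krichever \cite{DK}, which was justified for rational data in \cite{BGGM}; see \cite{GGM} for a survey. All of these results have $\nu=0$. The limit $\nu\to0$ at fixed $\e$ is studied in \cite{Mo}.

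The mathematical study of joint limits goes back to Schonbek \cite{Sc}, and has concentrated on regimes where viscosity wins and the convergence is strong. For the KdV--Burgers equation, Perthame and Ryzhik \cite{PR} showed that travelling waves converge to entropy shocks under the analogue of the condition $\nu/\e^2\to\infty$; see \cite{CEKS} for recent work on the stability of oscillatory profiles.

For the critical regime there is a formal theory. Gurevich and Pitaevskii \cite{GP} and Avilov, Krichever and Novikov \cite{AKN} proposed, for KdV--Burgers, that the dispersive shock survives and that viscosity enters its Whitham equations as a source term. The corresponding modulation equations for \eqref{BOB} were derived by Matsuno, Shchesnovich, Kamchatnov and Kraenkel \cite{MSKK}. We know of no published proof, for either equation, that such a damped system describes the Cauchy problem beyond breaking. We give one here for \eqref{BOB}.

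\subsection{Strategy and main results}
Let $R_0(t,x)=\min\{\la:\la=u_0(x-2t\la)\}$ be the lowest branch of the multivalued Burgers solution. The damped Whitham equations couple it to two further branches:
\begin{equation}\label{W}\tag{W}
\begin{gathered}
\p_tR_i+2R_i\p_xR_i=-\kappa\, b(R_0,R_1,R_2),\qquad i=1,2,\\
b(R_0,R_1,R_2)\coloneqq2(R_1-R_0)(R_2-R_0)(R_1+R_2-2R_0).
\end{gathered}
\end{equation}
They are posed between two free boundaries, at which the branches join to form one folded curve.

\begin{definition}\label{def}
A \emph{regular dispersive shock} on $[T_+,T]$ consists of curves $x_\pm\in C^1[T_+,T]$ and functions $R_1,R_2\in C^1(\cZ)\cap C(\overline\cZ)\cap W^{1,1}(\cZ)$ on $\cZ=\{x_-(t)<x<x_+(t)\}$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item We have $x_-=x_+$ at $t=T_+$, and $x_-<x_+<x_-+2\pi$ afterwards. The function $R_0$ is $C^1$ off the curve $x_-$ and extends continuously to it from each side.
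\item In $\cZ$ we have $R_0<R_1<R_2$ and \eqref{W}. On $x_+$ we have $R_1=R_2=\dot x_+/2$. On $x_-$ we have $R_1=R_0(t,x_-+0)=\dot x_-/2$ and $R_2=R_0(t,x_--0)$.
\item For some constant $C$, we have $\p_x(R_1+R_2)\ge-C$. The function $N\coloneqq\frac12\ddot x_++\kappa b|_{x=x_+}$ is locally Lipschitz on $(T_+,T]$, with $N\ge1/C$ and $\dot N\le CN$. Finally, $(\dot x_+-2R_0)^3$ is $C$-Lipschitz in $x$ on $[x_+,x_++1/C]$.
\end{enumerate}
\end{definition}

Condition (c) says that no new front is forming and that the fold at $x_+$ is nondegenerate. Below, $\cP_\zeta(x)=(1-|\zeta|^2)/|e^{ix}-\zeta|^2$ is the Poisson kernel, which is the profile of the periodic Benjamin--Ono waves.

\begin{theorem}[The limit at critical viscosity]\label{main}
Let $u_0\in C^\infty(\T,\R)$ and $\kappa\in[0,\infty)$.
\begin{enumerate}
\item If $u_0'$ attains its minimum at a single point, and $u_0'''>0$ there, then a regular dispersive shock exists on $[T_+,T]$ for some $T>T_+$.
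\item Suppose that a regular dispersive shock exists on $[T_+,T]$. As $\e\to0$ and $\nu/\e^2\to\kappa$,
\[
u^{\e,\nu}\to R_0+(R_2-R_1)\1_\cZ\qquad\text{in }C([0,T],L^2_w(\T)).
\]
Outside $\cZ$ the convergence is strong in $L^2$. Inside $\cZ$, for each $t$ and each $\eta\in C(\R)$,
\begin{equation}\label{young}
\eta(u^{\e,\nu}(t))\rightharpoonup\frac1{2\pi}\int_\T\eta\big(R_0+(R_2-R_1)\cP_r(\vartheta)\big)\,d\vartheta,\qquad r^2=\frac{R_1-R_0}{R_2-R_0}.
\end{equation}
\end{enumerate}
\end{theorem}

In the situation of part (1), different values of $\kappa$ give different limits, and none of them is $u_{\rm ent}$; see Remark \ref{rem:sharp}. We prove existence only for a short time after breaking. For $0<\kappa<\infty$ we do not identify the limit once several phases overlap. The following statements, however, hold for all times.

\begin{theorem}[Properties valid for all times]\label{alltime}
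Let $u_0\in C^\infty(\T,\R)$, and let $\e,\nu\to0$ with $\nu/\e^2\to\kappa\in[0,\infty]$.
\begin{enumerate}
\item Uniform bounds: if $\kappa<\infty$, then $\sup_{t\ge0}\|(\e\p_x)^mu^{\e,\nu}(t)\|_{L^\infty}$ stays bounded for each $m\ge0$.
\item Lower barrier: if $\kappa<\infty$, then every weak limit point $\bar u$ satisfies $\bar u\ge R_0$.
\item Dispersive regime: if $\kappa=0$, then $u^{\e,\nu}\to ZD[u_0]$ in $C([0,T],L^2_w(\T))$ for every $T$.
\item Viscous regime: if $\kappa=\infty$, then $u^{\e,\nu}\to u_{\rm ent}$ in $L^2((0,T)\times\T)$ for every $T$.
\end{enumerate}
\end{theorem}

The proofs are organized as follows. Section \ref{sec:prelim} collects facts about the Lax operator and the local conservation laws of the inviscid equation. In Section \ref{sec:lyap} we divide the positive Fourier modes of $u$ by $1+i\nu/\e$. For the new unknown, every tail of the trace formula is a Lyapunov functional (Proposition \ref{prop:lyap}). This yields the uniform bounds. In Section \ref{sec:kin} we pass to a kinetic function $f(t,x,\la)\in[0,1]$, the local density of Lax eigenvalues, and show that $f=1$ below $R_0$. Its moments obey balance laws whose viscous terms are not known functions of $f$. Proposition \ref{prop:key} controls one combination of these terms by the distance from $f$ to a one-phase state, uniformly up to the edges of the shock. This is enough to run a relative entropy argument in the sense of Dafermos \cite{Da}. Part (1) of Theorem \ref{main} is proved in the appendix.

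Our use of moments is modelled on the kinetic formulations of \cite{LPT,BC}. The rotation is suggested by the classical pole expansions for the Burgers and Benjamin--Ono equations \cite{CC,CLP}. Part (4) of Theorem \ref{alltime} is independent of the rest, and adapts arguments from \cite{DOW,GoP}.

\section{Preliminaries}\label{sec:prelim}
By Galilean invariance we assume that $u_0$ has mean zero. We write $\av g=\frac1{2\pi}\int_\T g\,dx$, $\av{g,h}=\av{g\bar h}$ and $\|g\|^2=\av{g,g}$. The projectors onto nonnegative, positive and negative frequencies are $\Pi,\Pi_+,\Pi_-$. We set $g_\pm=\Pi_\pm g$, $L^2_+=\Pi L^2$ and $H=-i\operatorname{sgn}D$. In this section $U$ is any smooth real function on $\T$.

\subsection{The Lax operator}
Let $Ag=\Pi(Ug)-\e Dg$ on $L^2_+$. We recall, after scaling, some results of G\'erard and Kappeler \cite{GK}. The operator $A$ has an orthonormal basis of eigenfunctions $e_j$, with simple eigenvalues $a_0>a_1>\cdots$. These are conserved by \eqref{BOB} when $\nu=0$. The gaps $\gamma_k\coloneqq a_{k-1}-a_k-\e$ are nonnegative, and
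\begin{gather}
\av{(z-A)^{-1}1,1}=\frac1{z-a_0}\prod_{k\ge1}\Big(1-\frac{\gamma_k}{z-a_k}\Big),\label{product}\\
a_j=\av U-\e j+\sum_{k>j}\gamma_k,\qquad \|U-\av U\|^2=2\e\sum_{k\ge1}k\gamma_k.\label{trace}
\end{gather}
Since $U$ is smooth, the gaps decay faster than any power of $k$ \cite{GKT}. Clearly $a_0\le\max U$. We set
\[
f_U\coloneqq\sum_{j\ge0}\1_{(a_j-\e,a_j)},\qquad E_n(U)\coloneqq\e\sum_{k>n}(k-n)\gamma_k.
\]
Then $0\le f_U\le1$. When $\av U=0$, \eqref{trace} gives
\begin{equation}\label{En}
E_n(U)=\e\sum_{j\ge n}(a_j+\e j)=\tfrac12\|U\|^2-\e\sum_{j<n}(a_j+\e j).
\end{equation}

\subsection{The local conservation laws}
The next lemma is a form of the Bock--Kruskal transformation \cite{BK}. What matters to us is that the flux of each density is essentially twice the next density.

\begin{lemma}\label{lem:laws}
There are real expressions $M_j[U]$ and $P_j[U]$, $j\ge0$, built from $U$ and constants by finitely many sums, products and applications of $\e|D|$, with the following properties. First,
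\begin{equation}\label{moments}
\av{M_j}=\int_\R\la^j(f_U-\1_{\la<0})\,d\la,
\end{equation}
and $P_j$ is the gradient of $U\mapsto\av{M_j}$. Next, $M_j=U^{j+1}/(j+1)$ if $\e=0$, and
\[
M_0=U,\quad M_1=\tfrac12U^2-\e|D|U,\qquad P_0=1,\quad P_1=U,\quad P_2=U^2-\e|D|U.
\]
Finally, if $\p_tU+\p_x(U^2-\e|D|U)=S$, and $M_j'$ denotes the differential of $M_j$, then
\begin{equation}\label{law}
\p_tM_j+2\p_xM_{j+1}=M_j'[U]S-\e|D|\p_xM_j-2\e\sum_{i+l=j-1}\Im(\p_x\Pi M_i\;\p_x\Pi M_l).
\end{equation}
\end{lemma}
\begin{proof}
We work with formal series in $1/z$, treating $z$ as real. Put
\[
w=\sum_{j\ge0}z^{-j}A^j1,\qquad \psi=\log\frac{|w|^2}{\av w}\eqqcolon\sum_{j\ge0}M_jz^{-j-1},\qquad e^\psi\eqqcolon\sum_{j\ge0}P_jz^{-j}.
\]
The mean is multiplicative on $L^2_+\cap C^\infty$, so $\av\psi=\log\av w$. Its gradient is $e^\psi/z$, and expanding the logarithm of \eqref{product} gives \eqref{moments}.

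Let $\mathcal A=z-U+\e D$, without projection. Then $\mathcal Aw-z$ has only negative frequencies. Hence $\bar w\mathcal Aw$ has no positive frequencies and has mean $z\av w$. Its imaginary part is $-\frac\e2\p_x|w|^2$, so its real part is $z\av w-\frac\e2|D||w|^2$. Dividing by $|w|^2$ gives
\[
ze^{-\psi}=z-U+\tfrac\e2\big(|D|\psi+e^{-\psi}|D|e^\psi\big).
\]
This determines the $M_j$ recursively and shows that they have the stated form.

By the chain rule, it suffices to prove \eqref{law} for $S=0$. With $\mathcal D_\pm=\p_t+2z\p_x-i\e\p_x^2\mp2(\p_xU_\pm)$, direct expansion gives
\[
\mathcal A\mathcal D_+-\mathcal D_-\mathcal A=\p_tU+\p_x(U^2-\e|D|U)=0.
\]
As $\mathcal D_-\mathcal Aw$ has only negative frequencies, $(z-A)\mathcal D_+w=0$, and so $\mathcal D_+w=0$. In particular $\av w$ is constant in time. Dividing $\mathcal D_+w=0$ by $w$ and taking real parts, we get
\[
\psi_t+2z\psi_x-2U_x+\e|D|\psi_x+2\e\Im\big[(\Pi\psi_x)^2\big]=0,
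\]
which is \eqref{law}.
\end{proof}

\subsection{The gauge transform and Blaschke products}
If $\av U=\e n$ with $n\in\Z$, then $B=\exp(\frac i\e\int_0^xU)$ is periodic, has winding number $n$, and satisfies $\e DB=UB$. This is Tao's gauge \cite{Ta}. We use it to measure how far $U$ is from a sum of Poisson kernels.

\begin{lemma}\label{lem:gauge}
Let $\av U=\e n$ and $\e\le\frac12$.
\begin{enumerate}[label=\roman*)]
\item For every $J\ge0$,
\[
\frac{\e^2}2\sum_{k<0}k(k+1)|\hat B(k)|^2\le\tfrac12\av{U^2+\e U}-\e\sum_{j<J}a_j.
\]
For $J=n\geq0$ the right-hand side equals $E_n(U)$.
\item If $B$ is a finite Blaschke product, then $E_n(U)=0$. If in addition $a_0\le K$, then $\|(\e\p_x)^mU\|_{L^\infty}\le C(m,K)$ for all $m$.
\item Suppose that, along a family with $n\to\infty$, each norm $\|B\|_{H^m}$ grows at most polynomially in $n$ and $\|\Pi_-B\|=O(n^{-\infty})$. Then there are Blaschke products $B_*$ of degree $n$ such that $B-B_*=O(n^{-\infty})$ in every $H^m$.
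\end{enumerate}
\end{lemma}
\begin{proof}
i) We have $a_j=-\e\av{D(\bar Be_j),\bar Be_j}\le\e\sum_{m\ge1}m|\av{e_j,Be^{-imx}}|^2$. By Bessel's inequality,
\[
\sum_{j<J}a_j\le\e\sum_{m\ge1}m\sum_{k\ge m}|\hat B(k)|^2=\frac\e2\sum_{k>0}k(k+1)|\hat B(k)|^2.
\]
On the other hand $\e^2\sum_{k\in\Z}k(k+1)|\hat B(k)|^2=\av{U^2+\e U}$. The last claim is \eqref{En} for $U-\e n$.

ii) The functions $Be^{imx}$, $m\ge0$, are eigenfunctions with eigenvalues $-\e m$, and they span a subspace of codimension $n$. Eigenvalues are at least $\e$ apart, so the other $n$ are positive. Thus $\gamma_k=0$ for $k>n$.

If $z_1,\dots,z_n$ are the zeros of $B$, then $U=\e\sum_i\cP_{z_i}$. Testing $A\le K$ on $(1-\bar\zeta e^{ix})^{-1}$ gives
\begin{equation}\label{poisson}
\av{U\cP_\zeta}\le K+\e|\zeta|^2/(1-|\zeta|^2).
\end{equation}
Since $\av{\cP_\zeta^2}=(1+|\zeta|^2)/(1-|\zeta|^2)$, the choice $\zeta=z_i$ yields $1-|z_i|^2\ge\e/K$. Therefore $|(\e\p_x)^m\cP_{z_i}|\le C\cP_{z_i}$, and so $|(\e\p_x)^mU|\le CU$. The case $m=1$ shows that $U(x)\le C\av{U\cP_\zeta}$ for $\zeta=(1-\e)e^{ix}$, and this is bounded by \eqref{poisson}.

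iii) By interpolation, $B-\Pi B$ and $g=\log|\Pi B|$ are $O(n^{-\infty})$ in every $H^m$. The function $B_*=e^{-g-iHg}\,\Pi B$ is smooth and unimodular, lies in $L^2_+$, and has winding number $n$.
\end{proof}

\section{Proving the main results}
Until Section \ref{sec:ent} we assume that $\e\to0$ and $\nu/\e^2\to\kappa<\infty$, and we write $u=u^{\e,\nu}$.

\subsection{Lyapunov functionals and uniform bounds}\label{sec:lyap}
Define a real function $U$ of mean zero by
\begin{equation}\label{rot}
u=U-\frac\nu\e HU,\qquad\text{that is,}\qquad u_+=\Big(1+\frac{i\nu}\e\Big)U_+.
\end{equation}
Projecting \eqref{BOB} gives $\p_tu_+=(\nu-i\e)\p_x^2u_+-\p_x(u_+^2+2\Pi|u_+|^2)$. Hence
\[
\p_tU_+=-\Big(1+\frac{i\nu}\e\Big)\p_x\big(i\e\p_xU_++U_+^2\big)-2\Big(1-\frac{i\nu}\e\Big)\p_x\Pi|U_+|^2.
\]
In real form this reads
\begin{equation}\label{Ueq}
\p_tU+\p_x(U^2-\e|D|U)=\frac\nu{\e^2}V[U],\qquad V[U]\coloneqq\e^2U_{xx}-\e|D|(HU)^2.
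\end{equation}
We shall use the equivalent expression
\begin{equation}\label{Y}
V=-2\Re(\e D\Pi Y),\qquad Y\coloneqq\e DU_+-U_+^2+2|U_+|^2.
\end{equation}
The quadratic term in $V$ is what makes the following statement true.

\begin{proposition}[Monotonicity of the spectral tails]\label{prop:lyap}
Let $U\in C^\infty(\T,\R)$, and let $\dot a_j=\av{|e_j|^2V[U]}$ be the derivative of $a_j$ in the direction $V[U]$. Then $\sum_{j\ge n}\dot a_j\le0$ for every $n\ge0$. Consequently:
\begin{enumerate}[label=\roman*)]
\item Every $E_n$ is nonincreasing along smooth solutions of \eqref{Ueq}.
\item If $Q=\sum_jQ_j\la^j$ is a polynomial with $Q'\ge0$ and $Q''\le0$ on $(-\infty,a_0]$, then $\sum_jQ_j\av{P_jV}\le0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Adding a constant to $U$ changes neither $e_j$ nor $V$, so for the first claim let $\av U=0$. Fix $j$, drop the index, and put $g=\Pi_-(Ue)=\Pi_-(U_-e)$. The eigenvalue equation is
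\begin{equation}\label{eig}
\e De=(U-a)e-g.
\end{equation}
Multiplying by $\bar e$ and subtracting the conjugate gives $\e D|e|^2=e\bar g-\bar eg$. So $\e D\Pi|e|^2=e\bar g$, and by \eqref{Y},
\[
\dot a=-2\Re\av{Y,e\bar g}=-2\Re\av{\bar Ye,g}.
\]
Here $\bar Y=-\e DU_--U_-^2+2U_+U_-$. The Leibniz rule and \eqref{eig} give
\[
\bar Ye=-\e D(U_-e)-aU_-e+3U_+U_-e-U_-g.
\]
Since $g$ and $U_-g$ have only negative frequencies, $\av{U_+U_-e,g}=\av{g,U_-g}=\av{U_+g,g}$. As $\Re(3U_+-U_-)=U$, we obtain
\[
\dot a=-2\av{(\e|D|+U-a)g,g}.
\]
Now $e^{-ix}\bar g_j=\Gamma e_j$, where $\Gamma h=\Pi(e^{-ix}U\bar h)$ is a Hankel operator. Its matrix $c_{jk}=\av{\Gamma e_j,e_k}=\av{e^{-ix}U\bar e_j\bar e_k}$ is symmetric. In these terms,
\begin{equation}\label{drift}
-\tfrac12\dot a_j=\e\av{(2D+1)\Gamma e_j,\Gamma e_j}+\sum_{k\ge0}(a_k-a_j)|c_{jk}|^2.
\end{equation}
The operator $\Gamma$ has a smooth kernel, so $\Gamma e_j=a_j^{-m}\Gamma A^me_j$ decays rapidly in $j$ in every Sobolev norm. We may therefore sum \eqref{drift} over $j\ge n$. The terms with $j,k\ge n$ cancel by symmetry, and those with $k<n\le j$ are nonnegative. This proves the first claim.

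By the identity $\e D\Pi|e_j|^2=e_j\bar g_j$, the derivatives of $a_j$ in smooth directions of mean zero decay rapidly, locally uniformly in $U$. This allows termwise differentiation of \eqref{En} and \eqref{moments}. Part i) follows because the left-hand side of \eqref{Ueq} is isospectral. For ii), we get $\sum Q_j\av{P_jV}=\sum\omega_j\dot a_j$ with $\omega_j=Q(a_j)-Q(a_j-\e)$. These weights are nonnegative and nondecreasing in $j$, so summation by parts concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alltime} (1)]
Let $M=\|u_0\|_{L^\infty}$ and $n_0=\lceil(M+2)/\e\rceil$. Note that $U(0)\to u_0$ in $C^\infty$. For $n\ge n_0$, nonstationary phase shows that the gauge $B$ of $U(0)+\e n$ has $\|\Pi_-B\|=O(n^{-\infty})$, uniformly in small $\e$. By Lemma \ref{lem:gauge} ii) and iii), $U(0)$ is then $O(n^{-\infty})$-close in $L^\infty$ to a function of mean zero for which $E_n=0$. The second formula in \eqref{En} and Proposition \ref{prop:lyap} give
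\begin{equation}\label{tail}
\e\gamma_{n+1}(t)\le E_n(U(t))\le E_n(U(0))\le C_mn^{-m}\qquad(n\ge n_0,\ m\ge0,\ t\ge0).
\end{equation}

We first deduce bounds that are polynomial in $1/\e$. The function \eqref{product} equals $\sum_j|\av{1,e_j}|^2/(z-a_j)$. It vanishes at $z=a_{k-1}-\e$ if $\gamma_k>0$, and it has no pole at $a_k$ if $\gamma_k=0$. In both cases $|\av{1,e_k}|^2\le\gamma_k/\e$. Moreover $\|U\|\le\|u\|\le\|u_0\|$, so $-\e k\le a_k\le C/\e$ by \eqref{trace}. Thus \eqref{tail} gives $\|A^m1\|\le\e^{-C_m}$. Since $A1=U_+$, elliptic regularity and induction on $m$ give $\|U(t)\|_{H^m}\le\e^{-C_m}$.

Next, let $B$ be the gauge of $U(t)+\e n_0$. By \eqref{tail} and Lemma \ref{lem:gauge} i), part iii) of that lemma applies to $e^{ix}B$. Hence, up to $O(\e^\infty)$ in every $H^m$, the function $U(t)+\e(n_0+1)$ has a Blaschke product as its gauge. Part ii) now shows that
\begin{equation}\label{tame}
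\|(\e\p_x)^mU(t)\|_{L^\infty}\le C_m\qquad(m\ge0)
\end{equation}
at all times at which $a_0(U(t))\le M+1$. At such times $\|u-U\|_{L^\infty}\le C\e\|HU\|_{L^\infty}\le C\e^{1/2}$.

Finally, let $e_0$ be the top eigenfunction for the potential $u$. By the Rayleigh principle, $y\mapsto\av{|e_0(\cdot-y)|^2u}$ is maximal at $y=0$. Therefore $\frac d{dt}a_0(u)=\nu\av{|e_0|^2u_{xx}}\le0$, and $a_0(u(t))\le M$. So $a_0(U(t))\le M+1$ implies $a_0(U(t))\le M+C\e^{1/2}$. By continuity, \eqref{tame} holds for all $t\geq0$ when $\e$ is small, and \eqref{rot} transfers it to $u$.
\end{proof}

\subsection{The kinetic limit}\label{sec:kin}
Since $u-U\to0$ uniformly, we work with $U$ from now on. Call a sequence of functions on $\T$, with parameters $\e\to0$, \emph{tame} if it satisfies bounds of the form \eqref{tame}. Tameness is preserved by products and by $\e|D|$. For smooth $\chi$, the commutator $[\e|D|,\chi]$ is $O(\e)$ on $L^2$. It sends tame sequences to sequences that tend to zero uniformly, together with all their $\e\p_x$-derivatives. Both facts follow from the singular integral formula for $|D|$. Along a tame sequence $V[U]$ is bounded in $L^2$. Commuting $\chi$ through the adjoint of $M_j'[U]$, we find
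\begin{equation}\label{adj}
\av{\chi M_j'[U]S}=\av{\chi P_jS}+o(1)\qquad\text{when $S$ is bounded in $L^2$.}
\end{equation}
Taking $S=\e U_x$ shows that $P_j\,\e U_x\rightharpoonup0$.

The next lemma turns inequalities between means into pointwise inequalities between weak limits.

\begin{lemma}[Blow-up]\label{lem:blow}
Consider a tame sequence $U$, with $|U|\le K$, along which all the densities $U^j$, $M_j$, $P_jV$ converge weakly in $L^2(\T)$. For a.e.\ $x_0$ there is another tame sequence, also bounded by $K$, along which the mean of each density tends to the value at $x_0$ of the corresponding weak limit.
\end{lemma}
\begin{proof}
Let $x_0$ be a Lebesgue point of all the limits, and $I$ a short interval centred at $x_0$. Take $\chi\in C_c^\infty(I,[0,1])$ equal to $1$ on an open subinterval $I'$. Regard $\tilde U=\chi U$ as a function on the circle $\R/|I|\Z$. After rescaling to $\T$, it is tame with parameter $2\pi\e/|I|$. Once $\e$ is small, the constants do not depend on $I$ or $\chi$.

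The kernels of $|D|$ and $H$ on the two circles differ by functions that are smooth near the diagonal. Hence, on compact subsets of $I'$, the differences $M_j[\tilde U]-M_j[U]$ and $P_j[\tilde U]-P_j[U]$ tend to zero uniformly. There we also have $H\tilde U=HU+\sigma$ with $\sigma$ bounded in $C^\infty$. Since $|D|H=-\p_x$, it follows that $V[\tilde U]-V[U]=2\sigma\,\e U_x+o(1)$ in $L^2_{\rm loc}(I')$. The first term contributes nothing in the limit, because $P_j\,\e U_x\rightharpoonup0$.

The densities of $\tilde U$ and $U$ thus have the same weak limits on $I'$. The set $I\setminus I'$ contributes $O((|I\setminus I'|/|I|)^{1/2})$ to the means for $\tilde U$. Let $\e\to0$, then $I'\uparrow I$, then $|I|\to0$, and take a diagonal sequence.
\end{proof}

We return to the solutions of \eqref{Ueq}. Fix $K>M+2$ with $|U|\le K$. The last two terms of \eqref{law} are $O(\e)$ as distributions, because the $k$-th Fourier coefficient of $\p_x\Pi M_i\,\p_x\Pi M_l$ is $O(k^2)$. So, along a subsequence, $M_j\to\bar M_j$ in $C([0,T],L^2_w)$ and $-P_jV\rightharpoonup d_j$ in $L^2((0,T)\times\T)$, for all $j$ and $T$. We have $d_0=0$, and by \eqref{adj},
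\begin{equation}\label{balance}
\p_t\bar M_j+2\p_x\bar M_{j+1}=-\kappa d_j,\qquad \bar M_j(0)=\frac{u_0^{j+1}}{j+1}.
\end{equation}

\begin{proposition}[The kinetic function]\label{prop:kin}
There is a measurable $f(t,x,\la)\in[0,1]$, equal to $\1_{\la<0}$ for $|\la|>K$, such that $\bar M_j=\int\la^j(f-\1_{\la<0})\,d\la$ for every $t$ and a.e.\ $x$. Moreover,
\begin{equation}\label{barrier}
f(t,x,\la)=1\qquad\text{for }\la<R_0(t,x).
\end{equation}
\end{proposition}
\begin{proof}
Fix $t$ and apply Lemma \ref{lem:blow} to a subsequence of $U(t)$. At a.e.\ $x$, let $f(t,x,\cdot)$ be a weak limit of $f_{\tilde U}$ along the blow-up sequence. The integrand in \eqref{moments} is nonnegative for odd $j$. Hence the moments are uniformly integrable, and those of $f-\1_{\la<0}$ are the $\bar M_j(t,x)$. By \eqref{tail} and $a_k\geq-\e k$, we have $\av{\bar M_{2j+1}(t)}\le K^{2j+2}$. So $\sum_jK_1^{-2j}\bar M_{2j+1}(t,x)$ is finite a.e.\ for every $K_1>K$. This gives the support property. It follows that $f$ is determined by its moments, and is measurable.

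Let $Q$ be a polynomial with $Q'\ge0$ and $Q''\le0$ on $(-\infty,K]$. By Proposition \ref{prop:lyap} ii) and Lemma \ref{lem:blow}, at each fixed time every weak limit point of $\sum Q_jP_jV$ is nonpositive. Fatou's lemma in $t$ then gives
\begin{equation}\label{sign}
\sum_jQ_jd_j\ge0\quad\text{a.e.}
\end{equation}
By separability, the null set can be chosen independent of $Q$.

Now let $\ell(t,x)$ be Lipschitz, with $|\ell|\le K$, $\ell(0)\le u_0$ and $\ell_t+2\ell\ell_x\le0$. Let $p$ be a polynomial with $p',p''\ge0$ on $[-2K,\infty)$. Use \eqref{balance} and \eqref{sign} with $Q=-p(\ell-\la)$. With all integrals taken over $\T\times[-K,K]$, we obtain
\[
\frac d{dt}\iint p(\ell-\la)(1-f)\le\iint p'(\ell-\la)(\ell_t+2\la\ell_x)(1-f).
\]
Such polynomials approximate $\max(s,0)^2$ in $C^1[-2K,2K]$, and $\ell_t+2\la\ell_x\le C|\ell-\la|$. Gronwall's inequality therefore shows that $f=1$ for $\la<\ell$.

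It remains to approximate $R_0$ by such functions. Since $R_0=\min\{\la:\la\ge u_0(x-2t\la)\}$, it is lower semicontinuous and satisfies $\p_xR_0\le1/(2t)$. It is also smooth for $t<T_+$. Thus
\[
\ell(t,x)=\min_{y\ge x}\big(R_0(t,y)+L(y-x)\big)
\]
is uniformly Lipschitz in $x$, and increases to $R_0$ as $L\to\infty$. If $y$ is a minimizer and $\la=R_0(t,y)$, then $\ell(t+s,x+2s\la)\le\ell(t,x)$ for all $s\geq-t$. So $\ell$ is Lipschitz in $t$, and $\ell_t+2\la\ell_x=0$ at points of differentiability. At such a point either $y=x$ and $\ell=\la$, or $\ell>\la$ and $\ell_x=-L$. In both cases $\ell_t+2\ell\ell_x\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alltime} (2) and (3)]
The limit of $u$ is $\bar M_0$, so (2) follows from \eqref{barrier}. If $\kappa=0$, then \eqref{balance} says that $f_t+2\la f_x=0$ and $f(0)=\1_{\la<u_0}$. Hence $\bar M_0$ is given by \eqref{ZD}, whatever the subsequence.
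\end{proof}

\subsection{The viscous terms near a one-phase state}
The periodic wave with parameters $R_0,R_1,R_2$ has the kinetic function $\1_{\la<R_0}+\1_{R_1<\la<R_2}$. When $R_0\le R_1\le R_2$, the quantity $\cE$ below is the distance from $f$ to this function in $L^1(|\Phi|\,d\la)$. The point of the estimate is that it is linear in $\cE$, with a constant that stays bounded when the branches merge.

\begin{proposition}[One-phase stability]\label{prop:key}
There is $C=C(K)$ such that the following holds at a.e.\ $(t,x)$. For all numbers $-K\le R_1\le R_2\le K$, put $\Phi(\la)=(\la-R_1)(\la-R_2)$. Then
\[
-d_2+(R_1+R_2)d_1+b(R_0,R_1,R_2)\int_{R_0}^\infty\Phi'f\,d\la\le C\cE,\qquad \cE\coloneqq\int_{R_0}^\infty\Phi f\,d\la+\frac{(R_2-R_1)^3}6.
\]
\end{proposition}
\begin{proof}
As in the proof of \eqref{sign}, it suffices to consider a blow-up sequence $U$ at $(t,x)$, and to replace $d_j$ by $-\lim\av{P_jV}$. The statement is invariant under a common shift of $U$, $\la$ and the $R_i$, so we take $R_0=0$. After a further shift of $U$ by $O(\e)$, we may assume that $\av U\in\e\Z$. Write
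\[
c=R_1+R_2,\qquad k=R_2-R_1,\qquad \mu=\lim\av U=\int_0^\infty f\,d\la,\qquad Z=U^2-\e|D|U-cU.
\]
Then $b=\frac12c(c^2-k^2)$, and the quantity to be estimated is the limit of $\av{ZV}+b\av Z$.

\smallskip\noindent\emph{Step 1: algebraic identities.} Let $\phi=U_++\frac12(\av U-c)\in L^2_+$, so that $U=\phi+\bar\phi+c$. Put
\[
G\coloneqq U\phi-\e D\phi=|\phi|^2+(\phi^2+c\phi-\e D\phi),\qquad G_1=\Pi_+G,\qquad G_2=\Pi_+\bar G.
\]
The bracket lies in $L^2_+$. Consequently,
\begin{equation}\label{G}
Z=G+\bar G,\qquad \Pi_+|\phi|^2=G_2,\qquad \|\phi\|^2=\av G+\tfrac14(c^2-\av U^2).
\end{equation}
In the notation \eqref{Y}, $\Pi_+Y=\Pi_+(\e D\phi-\phi^2+2|\phi|^2)=3G_2-G_1+cU_+$. Hence
\begin{align}
\av{ZV}+c\av{Z\,\e|D|U}&=2\Re\av{\e D(G_1-3G_2),G_1+G_2}\notag\\
&=4\av{\e DG,G}-2\av{\e DZ_+,Z_+}\le4\av{\e DG,G}.\label{ZV}
\end{align}
To treat the second term on the left, note that $\e D|\phi|^2=\phi\bar G-\bar\phi G$. Therefore
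\begin{align*}
\av{G\,\e D\phi}&=\av{|\phi|^2\e D\phi}=-\av{\phi\,\e D|\phi|^2}=\av{G|\phi|^2}-\av{\bar G\phi^2},\\
\av{\bar G\,\e D\phi}&=\av{\bar G(\phi^2+|\phi|^2+c\phi)}-\|G\|^2.
\end{align*}
The number $\av{G,\phi}$ is real. Adding these lines and using \eqref{G}, we find
\begin{align}
\av{Z\,\e|D|U}&=2\av{Z|\phi|^2}+2c\av{G,\phi}-2\|G\|^2\notag\\
&=\tfrac12(c^2-\av U^2)\av Z+2c\av{G,\phi}+O(\|G\|^2).\label{landau}
\end{align}
Finally, expanding the means of $(\phi+\bar\phi)^2$ and $(\phi+\bar\phi)^3$ gives
\[
\av{G,\phi}=\big\langle\tfrac13U^3-\tfrac\e2U|D|U-\tfrac c2U^2+\tfrac{c^2}4U\big\rangle-\tfrac1{12}\av U^3=\av{M_2-cM_1+\tfrac{c^2}4M_0}-\tfrac1{12}\av U^3.
\]
By \eqref{moments} and \eqref{barrier}, it follows that
\begin{equation}\label{Esplit}
\cE=\lim\av{G,\phi}+\tfrac1{12}(\mu-k)^2(\mu+2k).
\end{equation}

\smallskip\noindent\emph{Step 2: positivity.} Let $B$ be the gauge of $U$. Apply Lemma \ref{lem:gauge} i), with $J$ the number of positive eigenvalues, and \eqref{moments} with $j=1$. This gives
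\[
\frac{\e^2}2\sum_{l<0}l(l+1)|\hat B(l)|^2\le\int_{-\infty}^0|\la|(1-f_U)\,d\la+O(\e),
\]
which tends to zero by \eqref{barrier}. So, for each $\delta>0$, $\1_{\e D<-\delta}B$ tends to zero in $L^2$, and by interpolation in $L^4$.

Set $\Psi=B\bar\phi=\e DB-B(\phi+c)$. Since $\phi\in L^2_+$ is bounded in $L^4$, we also have $\1_{\e D<-\delta}\Psi\to0$ in $L^2$. The measures $\sum_l|\hat\Psi(l)|^2\delta_{\e l}$ have bounded moments of all orders. Along a subsequence they converge, with their moments, to a positive measure on $[0,\infty)$. Let $m_j$ be its moments. Because $\e D\Psi=B\bar G$, we have
\[
\av{G,\phi}\to m_1,\qquad\|G\|^2\to m_2,\qquad\av{U|G|^2}-\av{\e DG,G}\to m_3.
\]
Now combine \eqref{ZV}, \eqref{landau} and $|\av Z|\le2\|G\|$. Since $U$ is bounded,
\[
\lim\big(\av{ZV}+b\av Z\big)\le Cm_2-4m_3+C(\mu^2-k^2)^2.
\]
As $m_2\le\sqrt{m_1m_3}$, the right-hand side is at most $Cm_1+C(\mu^2-k^2)^2$. By \eqref{Esplit}, this is at most $C\cE$.
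\end{proof}

\subsection{Identifying the critical limit}
\begin{proof}[Proof of Theorem \ref{main} (2)]
Increase $K$ so that $|R_1|,|R_2|<K$, and set
\[
g=f-\1_{\la<R_0}-\1_\cZ\1_{R_1<\la<R_2},\qquad g_j=\int\la^jg\,d\la.
\]
By Definition \ref{def} (b), the functions $R_0^j+(R_2^j-R_1^j)\1_\cZ$ are continuous across both edges. So \eqref{W} and \eqref{balance} give
\begin{equation}\label{gj}
\p_tg_j+2\p_xg_{j+1}=-\kappa d_j+\kappa b\,(R_2^j-R_1^j)\1_\cZ.
\end{equation}
By \eqref{barrier}, $g=0$ for $\la<R_0$, and $g\ge0$ outside $\cZ$. Since $\av{g_0}=0$, we get $g=0$ for $t\le T_+$. The set of times at which $g=0$ is closed. It therefore suffices to show that $g(t_0)=0$, with $T_+\le t_0<T$, implies $g=0$ on a short interval $(t_0,t_1)$.

\smallskip\noindent\emph{Far from the shock.} Split the complement of $\cZ$ into
\[
\mathcal W=\{x_+(t)<x<x_*(t)\},\qquad\mathcal O=\{x_*(t)<x<x_-(t)+2\pi\},
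\]
where $x_*(t)=x_+(t_0)+2K(t-t_0)$. In $\mathcal O$ we have $\p_tg_0+2\p_xg_1=0$, with $g_0\geq0$ and $R_0g_0\le g_1\le Kg_0$. The left boundary of $\mathcal O$ has speed $2K$, and the right boundary has speed $\dot x_-\le2R_0(t,x_--0)$. Testing with cutoffs that approach $\1_{\mathcal O}$ from inside shows that no mass enters. Hence $g=0$ in $\mathcal O$.

\smallskip\noindent\emph{The relative entropy.} Define $\Phi=\la^2-c(t,x)\la+q(t,x)$ by
\[
\Phi=(\la-R_1)(\la-R_2)\ \text{ in }\cZ,\qquad\Phi=(\la-\tfrac12\dot x_+)^2+N(x-x_+)\ \text{ in }\mathcal W.
\]
The two definitions agree on $x_+$. Extend $c$ and $q$ to $\mathcal O$ as continuous functions, locally in $W^{1,1}$ for $t>t_0$, with $|c|\le2K$. Then $\Phi g=|\Phi||g|$ everywhere. By \eqref{gj}, in which the terms containing $b$ cancel, $\mathcal F(t)=\iint\Phi g\,d\la\,dx$ satisfies
\begin{equation}\label{dF}
\mathcal F'=\int_\T\Big[\int(\Phi_t+2\la\Phi_x)g\,d\la-\kappa(d_2-cd_1)\Big]dx.
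\end{equation}
We claim that the bracket is at most $C\int\Phi g\,d\la$. In $\mathcal O$ it is nonpositive, by Proposition \ref{prop:key} with both roots equal to $c/2$. In $\cZ$, the equations \eqref{W} give
\[
\Phi_t+2\la\Phi_x=\kappa b\,\Phi_\la-2c_x\Phi.
\]
There $\int\Phi_\la g=\int_{R_0}^\infty\Phi_\la f$ and $\int\Phi g=\cE$. So the claim follows from Proposition \ref{prop:key} and $c_x\ge-C$. In $\mathcal W$, the definition of $N$ gives
\[
\Phi_t+2\la\Phi_x=\kappa\,b|_{x=x_+}\Phi_\la+\dot N(x-x_+).
\]
We use Proposition \ref{prop:key} with both roots equal to $\dot x_+/2$, so that $b=\frac12(\dot x_+-2R_0)^3$. By Definition \ref{def} (c), both $\big|b-b|_{x=x_+}\big|$ and $\dot N(x-x_+)$ are at most $CN(x-x_+)\le C\Phi$. This proves the claim.

Thus $\mathcal F'\le C\mathcal F$ on $(t_0,t_1)$. As $t\downarrow t_0$, the contribution of $\cZ$ to $\mathcal F$ tends to zero by weak continuity of $g$. That of $\mathcal W$ is $O\big((t-t_0)+N(t-t_0)^2\big)$. Now $N$ is integrable, because it is positive and $\dot x_+$ is bounded. So $\liminf_{t\downarrow t_0}\mathcal F=0$, and Gronwall's inequality gives $g=0$. The limit $\bar M_0$ is therefore the one stated, for every subsequence.

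\smallskip\noindent\emph{The oscillations.} Outside $\cZ$ we have $2\bar M_1=\bar M_0^2$, so the convergence is strong there. Inside $\cZ$, fix $t$, take a blow-up sequence at a typical point, and use the notation of the proof of Proposition \ref{prop:key}. Since $\cE=0$, \eqref{Esplit} gives $\mu=k$ and $m_1=0$. Hence $m_2=0$, that is, $G\to0$ in $L^2$. By \eqref{G}, $|\phi|^2\to R_1R_2$ in $L^2$.

For $\chi\in C_c^\infty(\C)$ we have $0=\av{\e\p_x\chi(\phi)}=\av{d\chi(\phi)[iU\phi]}+o(1)$. So any limit of the distribution of $\phi$ is an invariant measure of the flow $\dot\phi=i(c+2\Re\phi)\phi$ on the circle $|\phi|^2=R_1R_2$. This circle is a single periodic orbit, namely
\[
\phi(s)=\frac{kre^{iks}}{1-re^{iks}}-R_1,\qquad r^2=\frac{R_1}{R_2},
\]
and along it $c+2\Re\phi=k\cP_r(ks)$. This proves \eqref{young} for polynomials $\eta$. The general case follows because $u$ is uniformly bounded.
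\end{proof}

\subsection{The viscous regime}\label{sec:ent}
\begin{proof}[Proof of Theorem \ref{alltime} (4)]
All space-time norms are over $(0,T)\times\T$. The energy identity bounds $\nu\iint u_x^2$, so $(\e+\nu)u_x\to0$ in $L^2$. Its local form is
\begin{equation}\label{energy}
\p_t\tfrac12u^2+\p_x\big(\tfrac23u^3+\mathcal R\big)=-\nu u_x^2,\qquad\mathcal R=\e\p_x^{-1}(u_x|D|u)-\e u|D|u-\nu uu_x.
\end{equation}
We use Calder\'on's inequality \cite{Ca}: $\|\p_x^{-1}(g\,\p_xh)\|_{L^{4/3}}\le C\|g\|_{L^2}\|h\|_{L^4}$ for $g,h\in L^2_+$. (On the circle it follows by bounding the Littlewood--Paley function of the left-hand side by the radial maximal function of $g$ times the Littlewood--Paley function of $h$.) Since $u_x|D|u=2\Im[(\p_xu_+)^2]$, it gives $\|\mathcal R\|_{L^{4/3}}=o(1)\|u\|_{L^4}$.

Let $h^\e$ be the potential defined by $h^\e_x=u$, $h^\e_t=-u^2+\e|D|u+\nu u_x$ and $h^\e(0)=\p_x^{-1}u_0$. It is uniformly bounded. Testing \eqref{energy} with $h^\e$ gives $\frac16\|u\|_{L^4}^4\le C+o(1)\|u\|_{L^4}^2$. So $u$ is bounded in $L^4$, and along a subsequence $h^\e\to h$ uniformly. By convexity $h_t+h_x^2\le0$ a.e., and mollifying shows that $h$ is a viscosity subsolution of $h_t+h_x^2=0$.

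To see that it is a supersolution, we follow \cite{DOW}. Suppose that $\zeta\in C^1$ and that $h-\zeta$ has a strict local minimum $0$ at an interior point. Let $(\tau,p)=(\zeta_t,\zeta_x)$ at that point. For small $\delta$ and $\e$, the function $\omega=\max(\zeta+\delta-h^\e,0)$ has compact support in a small ball around it. Let $m_j$ be the mean of $u^j$ over this ball with weight $\omega$. We let $\e\to0$ and then $\delta\to0$. The derivatives of $\omega^2$ integrate to zero, so $m_1\to p$ and $m_2\to-\tau$. Testing \eqref{energy} with $\omega^2$ gives
\[
\tfrac16m_4\le\tfrac12\tau m_2+\tfrac23pm_3+o(1)(1+m_4).
\]
Thus $m_4$ is bounded and $m_4-4m_1m_3+3m_2^2\le o(1)$. The left-hand side is half the fourth moment of the difference of two independent samples of $u$. It is therefore at least $2(m_2-m_1^2)^2$, and we conclude that $\tau+p^2=0$.

By uniqueness of viscosity solutions \cite{CL}, $h$ is the Hopf--Lax solution. So $u\rightharpoonup h_x=u_{\rm ent}$ and $u^2\rightharpoonup-h_t=u_{\rm ent}^2$, which gives strong convergence.
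\end{proof}

\appendix
\section{Solving the damped Whitham equations past breaking}
\begin{proof}[Proof of Theorem \ref{main} (1)]
\emph{Hodograph variables.} Let $\la_c$ be the value of $u_0$ at the minimum point of $u_0'$. Invert $u_0$ near that point, and put $X_0(t,\la)=u_0^{-1}(\la)+2t\la$ and $\theta=\sqrt{t-T_+}$. For some $\alpha>0$,
\begin{equation}\label{X0}
\p_\la X_0=2\theta^2-2\alpha^{-2}(\la-\la_c)^2+O(|\la-\la_c|^3).
\end{equation}
For small $\theta$, $X_0$ has a local minimum $x_-(t)$ at $\la_-=\la_c-\alpha\theta+O(\theta^2)$. It takes the same value again at $\la_-+L$, where $L=3\alpha\theta+O(\theta^2)$. Both $\la_-$ and $L$ are smooth in $\theta$, and $R_0$ is smooth off the curve $x_-$. With $\la=\la_-+Ly$, we have
\[
X_0=x_-+\theta^3y^2(1-y)S(\theta,y),
\]
where $S$ is smooth for $|y|\le2$ and $S(0,\cdot)$ is a positive constant. We seek $R_1<R_2$ as the two roots of $X(t,\la)=x$, where
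\[
X=x_-+\theta^3Y,\qquad Y=y^2(1-y)(S+\theta\xi),\qquad0<y<1.
\]
In these variables \eqref{W} reads $X_t=2\la+\kappa bX_\la$, and
\[
b=2L^3\beta,\qquad\beta=(y-r)(y^*-r)(y+y^*-2r).
\]
Here $y^*\in(0,1)$ is the other point at which $Y$ takes the value $Y(y)$, and $r\le0$ solves $r^2(1-r)S(\theta,r)=Y(y)$.

We use the coordinates $\tau=\log\theta\le\tau_0$ and $s=\log\frac y{1-y}\in\R$. All $C^m$ norms refer to $(\tau,s)$. Put $\mu=y(1-y)$ and $a=\theta\p_\theta y|_\la=\frac13-y+O(\theta)$. The equation becomes
\begin{equation}\label{xi}
\mu(\xi_\tau+4\xi)+a(\p_s+2-3y)\xi=4\kappa\theta L^2\beta\,(\p_s+2-3y)(S+\theta\xi).
\end{equation}

\smallskip\noindent\emph{The coefficient $\beta$.} Suppose that $\|\xi\|_{C^3}\le1$ and that $e^{\tau_0}$ is small. Up to a constant, $\log Y$ is a $C^3$-small perturbation of $2s-3\log(1+e^s)$. So it has one nondegenerate maximum $s_*(\tau)$, which is Lipschitz in $\tau$, and $|\p_s\log Y|\asymp\min(1,|s-s_*|)$. Away from $s_*$, the implicit function theorem bounds $y^*$ in $C^3$. Near $s_*$, we apply that theorem to the difference quotient of $\log Y$ between $s$ and a second point $s'$. This quotient is bounded in $C^2$, and its third derivatives are $O(1/|s-s'|)$. Finally, $r$ is a smooth function of $(\theta,\sqrt Y)$. Altogether,
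\begin{equation}\label{beta}
\|\beta\|_{C^2}\le C,\qquad|\nabla^3\beta|\le C(1+|s-s_*|^{-1}).
\end{equation}
The singularity is harmless, because the last factor in \eqref{xi} equals $(S+\theta\xi)\p_s\log Y$ and vanishes at $s_*$.

\smallskip\noindent\emph{Construction.} In \eqref{xi}, replace $\beta$ by $\beta_\delta=\chi_\delta\cdot(\varrho_\delta*\beta)$. Here $\varrho_\delta$ is a mollifier supported in $\{\delta<\tau<2\delta,\ |s|<\delta\}$, and the $\chi_\delta\in C_c^\infty(\R^2)$ are bounded in $C^3$ and tend to $1$ locally. Because of the delay, the equation is linear on successive strips in $\tau$, and we solve it by characteristics with $\xi=0$ in the far past. For large $|s|$ the characteristics move inwards, so $\xi$ is smooth with bounded support. As long as $\|\xi\|_{C^3}\le1$, \eqref{beta} gives
\[
\|\beta_\delta\|_{C^2}\le C,\qquad|\nabla^3\beta_\delta|\le C\big(1+(|s-s_*|+\delta)^{-1}\big).
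\]

At $\theta=0$ the left-hand side of \eqref{xi} is $\mu\xi_\tau+(\frac13-y)\xi_s+(\frac23+\mu)\xi$. Hence, for $i+j\le3$, the derivative $\xi_{ij}=\p_\tau^i\p_s^j\xi$ satisfies
\[
\mu\,\p_\tau\xi_{ij}+\tilde a\,\p_s\xi_{ij}+\big(\tfrac23+(1-j)\mu\big)\xi_{ij}=O(\theta)+O\Big(\sum_{j'<j,\ i'+j'\le3}|\xi_{i'j'}|\Big),
\]
where $\tilde a=a-4\kappa\theta^2L^2\beta_\delta$. As $\mu\le\frac14$, the zeroth-order coefficient is at least $\frac16$. The maximum principle and induction on $j$ give $\|\xi\|_{C^3}\le Ce^{\tau_0}\le\frac12$, for a choice of $\tau_0$ independent of $\delta$. By continuity this bound persists up to $\tau_0$. Letting $\delta\to0$ along a subsequence, we obtain a solution of \eqref{xi} with $\|\xi\|_{W^{3,\infty}}\le1$.

\smallskip\noindent\emph{Regularity of the shock.} Let $x_+(t)=X(t,\la_+(t))$ be the maximum of $X$ over $0<y<1$. The boundary conditions in Definition \ref{def} (b) follow from the form of $Y$ and from $X_t=2\la+\kappa bX_\la$. The $R_i$ are monotone in $x$, so by \eqref{W} they lie in $W^{1,1}$. It remains to check (c).

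For $y<y^*$, the sign of $\p_x(R_1+R_2)$ is that of $1/Y_y(y)+1/Y_y(y^*)$. This is positive when $y$ is small. For the remaining $y$ we have $Y_{yyy}<0$ on $(y,y^*)$, provided that $\theta$ is small. Then
\[
Y_y(y)+Y_y(y^*)=\frac1{y^*-y}\int_y^{y^*}(v-y)(y^*-v)Y_{yyy}(v)\,dv<0,
\]
while $Y_y(y)Y_y(y^*)<0$. So $\p_x(R_1+R_2)>0$ throughout $\cZ$.

Differentiating $X_\la(t,\la_+)=0$ gives $N=\dot\la_++\kappa b=-2/X_{\la\la}(t,\la_+)$. Thus $\theta N$ is a positive constant up to $O(\theta)$, and $\p_\tau(\theta N)=O(\theta)$. Hence $N$ is positive and decreasing. Lastly, for $x\ge x_+$ in a fixed neighbourhood of the shock, we have $R_0\le\la_c-\frac32\alpha\theta$. So \eqref{X0} gives $|\p_xR_0|\le C(\la_+-R_0)^{-2}$, which is the required Lipschitz bound.
\end{proof}

\begin{remark}[The limit depends on $\kappa$]\label{rem:sharp}
For the shock just constructed, $b\sim\theta^3$, $R_2-R_1\sim\theta$ and $x_+-x_-\sim\theta^3$. By \eqref{W}, the energy lost in the limit is
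\[
\lim\int_\T\big(u_0^2-u^{\e,\nu}(t)^2\big)\,dx=2\kappa\int_{T_+}^t\!\int_{x_-}^{x_+}b\,(R_2-R_1)\,dx\,dt'=(c_0+o(1))\,\kappa\,(t-T_+)^{9/2}
\]
as $t\downarrow T_+$, where $c_0>0$ depends only on $u_0$. This quantity is determined by the weak limit $\bar M_0$, because $\p_t\bar M_0+2\p_x\bar M_1=0$, and $2\bar M_1=\bar M_0^2$ outside $\cZ$. So distinct values of $\kappa$ give distinct limits. Each of these limits is continuous, whereas $u_{\rm ent}$ has a jump. For such data, the conditions on $\nu/\e^2$ in parts (3) and (4) of Theorem \ref{alltime} are therefore also necessary.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AKN} V.~V. Avilov, I.~M. Krichever and S.~P. Novikov, Evolution of a Whitham zone in the Korteweg--de Vries theory, \emph{Sov. Phys. Dokl.} 32 (1987).
\bibitem{BGGM} E. Blackstone, L. Gassot, P. G\'erard and P.~D. Miller, The Benjamin--Ono equation in the zero-dispersion limit for rational initial data: generation of dispersive shock waves, arXiv:2410.17405.
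\bibitem{BK} T.~L. Bock and M.~D. Kruskal, A two-parameter Miura transformation of the Benjamin--Ono equation, \emph{Phys. Lett. A} 74 (1979).
\bibitem{Br} Y. Brenier, Averaged multivalued solutions for scalar conservation laws, \emph{SIAM J. Numer. Anal.} 21 (1984).
\bibitem{BC} Y. Brenier and L. Corrias, A kinetic formulation for multi-branch entropy solutions of scalar conservation laws, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 15 (1998).
\bibitem{Ca} A.~P. Calder\'on, Commutators of singular integral operators, \emph{Proc. Nat. Acad. Sci. U.S.A.} 53 (1965).
\bibitem{CEKS} G. Chen, N. Eun, M.-J. Kang and Y. Shen, Uniform stability of oscillatory shocks for KdV--Burgers equation, arXiv:2602.22652.
\bibitem{CLP} H.~H. Chen, Y.~C. Lee and N.~R. Pereira, Algebraic internal wave solitons and the integrable Calogero--Moser--Sutherland $N$-body problem, \emph{Phys. Fluids} 22 (1979).
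\bibitem{CC} D.~V. Choodnovsky and G.~V. Choodnovsky, Pole expansions of nonlinear partial differential equations, \emph{Nuovo Cimento B} 40 (1977).
\bibitem{CL} M.~G. Crandall and P.-L. Lions, Viscosity solutions of Hamilton--Jacobi equations, \emph{Trans. Amer. Math. Soc.} 277 (1983).
\bibitem{Da} C.~M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979).
\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, Minimal entropy conditions for Burgers equation, \emph{Quart. Appl. Math.} 62 (2004).
\bibitem{DK} S.~Yu. Dobrokhotov and I.~M. Krichever, Multi-phase solutions of the Benjamin--Ono equation and their averaging, \emph{Math. Notes} 49 (1991).
\bibitem{ER} P.~M. Edwin and B. Roberts, The Benjamin--Ono--Burgers equation: an application in solar physics, \emph{Wave Motion} 8 (1986).
\bibitem{Ga} L. Gassot, Zero-dispersion limit for the Benjamin--Ono equation on the torus with bell shaped initial data, \emph{Comm. Math. Phys.} 401 (2023).
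\bibitem{GGM} L. Gassot, P. G\'erard and P.~D. Miller, An explicit formula for the solution of the Benjamin--Ono equation and its applications, arXiv:2610.00770.
\bibitem{Ge} P. G\'erard, The zero dispersion limit for the Benjamin--Ono equation on the line, arXiv:2307.12768.
\bibitem{GK} P. G\'erard and T. Kappeler, On the integrability of the Benjamin--Ono equation on the torus, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{GKT} P. G\'erard, T. Kappeler and P. Topalov, Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions, \emph{Acta Math.} 231 (2023).
\bibitem{GoP} F. Golse and B. Perthame, Optimal regularizing effect for scalar conservation laws, \emph{Rev. Mat. Iberoam.} 29 (2013).
\bibitem{GP} A.~V. Gurevich and L.~P. Pitaevskii, Averaged description of waves in the Korteweg--de Vries--Burgers equation, \emph{Sov. Phys. JETP} 66 (1987).
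\bibitem{LL} P.~D. Lax and C.~D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I--III, \emph{Comm. Pure Appl. Math.} 36 (1983).
\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations, \emph{J. Amer. Math. Soc.} 7 (1994).
\bibitem{Ma} O. M{\ae}hlen, The zero-dispersion limit for the Benjamin--Ono equation on the circle, arXiv:2509.14134.
\bibitem{MSKK} Y. Matsuno, V.~S. Shchesnovich, A.~M. Kamchatnov and R.~A. Kraenkel, Whitham method for the Benjamin--Ono--Burgers equation and dispersive shocks, \emph{Phys. Rev. E} 75 (2007).
\bibitem{MX} P.~D. Miller and Z. Xu, On the zero-dispersion limit of the Benjamin--Ono Cauchy problem for positive initial data, \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{Mo} L. Molinet, A note on the inviscid limit of the Benjamin--Ono--Burgers equation in the energy space, arXiv:1110.2352.
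\bibitem{PR} B. Perthame and L. Ryzhik, Moderate dispersion in conservation laws with convex fluxes, \emph{Commun. Math. Sci.} 5 (2007).
\bibitem{Sc} M.~E. Schonbek, Convergence of solutions to nonlinear dispersive equations, \emph{Comm. Partial Differential Equations} 7 (1982).
\bibitem{Ta} T. Tao, Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$, \emph{J. Hyperbolic Differ. Equ.} 1 (2004).
\end{thebibliography}

\end{document}
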